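\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{definition*}{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb Z_{\ge 0}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\UU}{\mathsf U}
\newcommand{\ex}{\mathbf{ex}}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\om}{\omega}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\supp}{supp}
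\DeclareMathOperator{\hgt}{ht}

\begin{document}
\title{Canonical bases of quantum cluster algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach a canonical basis of Kazhdan--Lusztig type to every quantum cluster algebra over $\Z[q^{\pm1/2}]$, with no condition on its skew-symmetrizable exchange matrix. It is a topological basis of the formal upper cluster algebra, it does not depend on the seed, and it contains all quantum cluster monomials. If a reddening sequence exists, it is a basis of the upper quantum cluster algebra itself. It is then the common triangular basis in the sense of Qin, and it is almost orthonormal for a mutation invariant analog of the Kashiwara--Lusztig form. As an application, we prove that for the integral forms of symmetric quantum nilpotent algebras, the Kazhdan--Lusztig basis built from the PBW basis contains all quantum cluster monomials. The proofs use no categorification and no positivity.
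\end{abstract}
\maketitle

\section{Introduction}

\subsection{Problems for bases of quantum cluster algebras}
Cluster algebras \cite{FZ} and their quantizations \cite{BZ1} were designed as a combinatorial framework for dual canonical bases. Those bases are singled out by a bar involution and a condition on powers of $q$, so their natural ground ring is
\[
\cA:=\Z[q^{\pm1/2}].
\]
Goodearl and Yakimov \cite{GY} constructed quantum cluster structures over $\cA$ on the integral forms of symmetric quantum nilpotent algebras, and in particular on the quantum unipotent cells of all symmetrizable Kac--Moody algebras. Once integral structures are available, two problems come next:
\begin{enumerate}
\item Does an arbitrary quantum cluster algebra have an analog of the dual canonical basis, which is independent of the seed and contains all cluster monomials?
\item For an integral form of a quantum nilpotent algebra, does the basis obtained from the PBW basis by the Kazhdan--Lusztig algorithm contain all cluster monomials?
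\end{enumerate}

For quantum unipotent cells, Problem (2) was solved by Kang, Kashiwara, Kim and Oh \cite{KKKO} in symmetric type (see also \cite{Q1}), and by Qin \cite{Q2} and McNamara \cite{M} in symmetrizable type. Problem (1) was made precise by the triangular bases of Berenstein and Zelevinsky \cite{BZ2} for acyclic seeds, and then by Qin's \emph{common triangular bases} \cite{Q1}. The latter are defined for injective-reachable seeds, that is, for seeds with a reddening sequence. They were constructed for almost all known cluster algebras of Lie theoretic origin in \cite{Q3}, by reduction to quantum unipotent cells; for surfaces see \cite{QS}. Theta bases exist much more generally \cite{GHKK,DM}, but they differ from the dual canonical basis already for the Kronecker quiver.

\subsection{Main results}
We solve Problem (2) for the algebras of \cite{GY} over $\cA$. We solve Problem (1) for every quantum seed, provided that formal Laurent series are allowed when there is no reddening sequence, as they are for theta functions.

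Put $v:=q^{-1/2}$. A quantum seed $t$ has a quantum torus with a bar-invariant basis $X^m$, $m\in\Z^N$. The columns of its exchange matrix generate a free monoid $\Ga_t^+\subset\Z^N$. In Section \ref{sec:S} we define, by an explicit recursion, a series
\[
S_t\in 1+\sum_{0\ne\ga\in\Ga_t^+}v\Z[[v]]\,X^\ga .
\]
It is a corrected form of the Donaldson--Thomas series of $t$. If $t$ has a maximal green sequence, it is the product of quantum dilogarithms along that sequence.

\begin{definition*}
For $g\in\Z^N$, let $L^t_g$ be the unique bar-invariant formal Laurent series over $\cA$ such that
\begin{equation}\label{def}
L_g^t\,S_t\equiv X^g \mod v\Z[[v]].
\end{equation}
\end{definition*}

A \emph{tropical point} $g$ is a family of vectors $g_t\in\Z^N$, one for each seed, related by the usual piecewise linear mutation rule.

\begin{theoremA}
For every quantum cluster algebra and every tropical point $g$, the series $L^t_{g_t}$ are the expansions, in the various seeds $t$, of a single element $L_g$ of the formal upper cluster algebra. The elements $L_g$ form a topological $\cA$-basis of that algebra and include all quantum cluster monomials. For every cluster monomial $x$ and every $g$, there are $n\in\Z$ and a tropical point $g'$ such that
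\[
v^n\,xL_g\in L_{g'}+\sum_{h\ne g'}v\Z[v]\,L_h .
\]
\end{theoremA}

\begin{theoremB}
Let $\UU$ be the upper quantum cluster algebra over $\cA$ of an injective-reachable seed, with frozen variables inverted.
\begin{enumerate}
\item[(a)] The elements $L_g$ form an $\cA$-basis of $\UU$. It is the common triangular basis.
\item[(b)] For $Z,Z'\in\UU$, the sum of products of coefficients
\[
(Z,Z'):=\sum_m(ZS_t)_m(Z'S_t)_m
\]
converges in $\Z((v))$ and does not depend on $t$. The elements $\pm L_g$ are exactly the bar-invariant $Z\in\UU$ with $(Z,Z)\in1+v\Z[[v]]$.
\item[(c)] The $\cA$-algebra $\UU$ is finitely generated and noetherian.
\end{enumerate}
\end{theoremB}

\begin{theoremC}
Let $R_\cA$ be an $\cA$-form of a symmetric quantum nilpotent algebra which satisfies the hypotheses of \cite[Theorem 4.8]{GY}, with all scalars $\nu_{lj}$ powers of $q^{1/2}$. The Kazhdan--Lusztig basis of $R_\cA$ attached to its PBW basis consists of those $L_g$ which lie in $R_\cA$. In particular, it contains all quantum cluster monomials.
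\end{theoremC}

Theorem C was known for quantum unipotent cells and, more generally, for double Bott--Samelson cells \cite{Q3}. On the Poisson side, the Lie theoretic examples are only a small part of the class of symmetric nilpotent algebras \cite{LM}. Even for quantum unipotent cells, the proof below is new.

The idea of recovering a basis from the Donaldson--Thomas series comes from physics. For quivers, Gaiotto \cite{Ga} defined bar-invariant formal series from the spectrum generator by a recursion of the kind \eqref{def}. He conjectured that the resulting algebra is the upper cluster algebra \cite[Conjecture 7]{Ga}. Theorem B(a) and Proposition \ref{green} prove this statement for quantum seeds with a maximal green sequence, the spectrum generator being the product of dilogarithms along it. The mutation rule expected of $S_t$ appears in \cite{AG}. So does the pairing of Theorem B(b), as a Schur index whose existence is left as a problem. A recent preprint of Fei and Liu \cite{FL} approaches upper global bases of quantum cluster algebras through crystal lattices and products of cluster monomials. We have not made a detailed comparison with it, and Theorem B(a) may overlap with its results.

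Two points make the proof of Theorem A work. First, the series supplied by the cluster scattering diagram is in general not congruent to $1$ (Example \ref{triangle}). We correct it in a way that commutes with mutation, using the attractor data of Kontsevich and Soibelman \cite{KS}; compare \cite[Proposition 1.20, Theorem 1.24]{GHKK}. Second, both $S_t$ and $L^t_g$ are determined by conditions in a single seed. For two adjacent seeds we solve the two sets of conditions simultaneously, by a computation in rank one, and then appeal to uniqueness.

Without a reddening sequence, some $L_g$ may be infinite series, and we do not claim that the finite ones span $\UU$. We also make no claim of positivity, which fails for dual canonical bases of nonsymmetric type.

\subsection{Notation and conventions}
Set $\cK:=\Z((v))$, $\cO:=\Z[[v]]$ and $[a]_+:=\max(a,0)$; the last operation is applied to vectors entrywise. The bar involution of $\cA=\Z[v^{\pm1}]$ sends $v$ to $v^{-1}$. We have
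\begin{equation}\label{split}
\cK=\Z[v^{-1}]\oplus v\cO=\{c\in\cA\mid\bar c=c\}\oplus v\cO .
\end{equation}
For a series $V=\sum V_mX^m$ over $\cK$, let $\supp V:=\{m\mid V_m\neq0\}$. We write $V\equiv V'$ if all coefficients of $V-V'$ lie in $v\cO$. The standard basis of $\Z^N$ is $e_1,\dots,e_N$, and $m_i$ is the $i$-th coordinate of $m\in\Z^N$. For a positive power $w$ of $v$, the quantum dilogarithm is
\[
E_w(Y):=\prod_{i\ge0}(1+w^{2i+1}Y)^{-1}=\sum_{j\ge0}\epsilon_j(w)Y^j,\qquad
\epsilon_j(w)=\frac{(-w)^j}{(1-w^2)\cdots(1-w^{2j})}\in v^j\cO .
\]

\section{Quantum cluster algebras}

\subsection{Seeds}
We follow \cite{BZ1}. Fix $N$ and a set $\ex\subseteq\{1,\dots,N\}$ of exchangeable indices. A quantum seed $t$ provides a quantum torus $\cT_t$ with $\cA$-basis $X^m$, $m\in\Z^N$, and product
\[
X^mX^{m'}=v^{\om(m,m')}X^{m+m'},
\]
where $\om=\om_t$ is an integral skew-symmetric form. It also provides an exchange matrix with columns $b_k=(b_{ik})_i\in\Z^N$, $k\in\ex$, such that
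\begin{equation}\label{compat}
\om(m,b_k)=d_km_k,\qquad \forall\,m\in\Z^N,\ k\in\ex,
\end{equation}
for some positive integers $d_k$. Hence the $b_k$ are linearly independent and $b_{kk}=0$. Let $\Ga_t$ and $\Ga_t^+$ be the group and the monoid generated by the $b_k$.

Write $m\le m'$ if $m'-m\in\Ga_t^+$. A subset of $\Z^N$ is \emph{bounded} (for $t$) if it lies in $F+\Ga^+_t$ for a finite set $F$. Each element of a bounded set has only finitely many predecessors in that set. The series over $\cA$ with bounded support form an algebra $\widehat\cT_t$, and the same holds over $\cK$. The bar involution of $\widehat\cT_t$ is the antiautomorphism which fixes all $X^m$ and inverts $v$. A series is \emph{pointed at $g$} if it is supported in $g+\Ga_t^+$ and $X^g$ has coefficient $1$; then $g$ is its \emph{degree}.

Iterated mutations produce a tree of seeds, whose tori lie in one division algebra and which share the integers $d_k$. The upper quantum cluster algebra is $\UU:=\bigcap_t\cT_t$. For $Z\in\cT_t$, we write $Z_t$ for its expansion in the basis of $\cT_t$. The \emph{cluster monomials} of $t$ are the $X^a$ with $a_k\ge0$ for all $k\in\ex$.

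\subsection{A single mutation}\label{single}
Let $t'$ be the mutation of $t$ in direction $k$. Put $b:=b_k$ and $w:=v^{d_k}$. Let $\iota$ be the automorphism of $\Z^N$ which fixes $e_i$ for $i\neq k$ and sends $e_k$ to $-e_k+[-b]_+$. By the definition of mutation, the new cluster variable is $X^{\iota(e_k)}+X^{\iota(e_k)+b}$, and $\om_{t'}$ is the pullback of $\om_t$ by $\iota$.

Whenever we consider one mutation, \emph{we transport all exponents at $t'$ by $\iota$}. Then $Z_t$ and $Z_{t'}$ are two different expressions in the same symbols $X^m$, with the same product. The matrix mutation rule shows that the columns of $t'$ become
\begin{equation}\label{newcol}
b_k'=-b,\qquad b_j'=b_j+[b_{kj}]_+b\quad(j\ne k).
\end{equation}
Abbreviate $\Ga:=\Ga_t=\Ga_{t'}$, $\Ga^+:=\Ga_t^+$ and $\Ga'^+:=\Ga_{t'}^+$. The \emph{height} of $\ga=\sum n_jb_j\in\Ga$ is $\hgt\ga:=\sum_{j\ne k}n_j$. A \emph{line} is a coset of $\Z b$ in $\Z^N$; the coordinate $m_k$ is constant on each line. Define
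\[
\vp(m):=m+[m_k]_+b,\qquad \tau(m):=m+m_kb .
\]
The map $\vp$ is a translation on each line, and $\vp(b_j)=b_j'$ for $j\neq k$. The map $\tau$ is linear and preserves $\om$, so it acts multiplicatively on series. Set
\[
E:=E_w(X^b),\qquad E':=E_w(X^{-b}).
\]
For $m\in\Z^N$ with $r:=m_k$, set
\[
P_m:=\sum_{j=0}^{[-r]_+}\genfrac[]{0pt}{}{[-r]_+}{j}_wX^{m+jb},\qquad
P'_m:=\sum_{j=0}^{[r]_+}\genfrac[]{0pt}{}{[r]_+}{j}_wX^{m+jb},
\]
with bar-invariant Gaussian binomial coefficients. Thus $P_m$ is pointed at $m$ for $t$, and $P'_m$ is pointed at $\vp(m)$ for $t'$. Moreover, $P_m=X^m$ if $r\ge0$, and $P_m'=X^m$ if $r\le0$. Finally, let
\[
\Delta_g:=\{m\in g+\Ga^+\mid \vp(m)\in\vp(g)+\Ga'^+\}.
\]
This set has finitely many elements with a given value of $\hgt(m-g)$, and $g$ is the only one with value $0$. If $m\in\Delta_g$, then $\Delta_m\subseteq\Delta_g$.

\begin{lemma}\label{strings}
{\rm(a)} For all $m\in\Z^N$, with $r=m_k$,
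\begin{align*}
P_mE=EP'_m&=\sum_{j\ge0}\epsilon_j(w)w^{|r|j}X^{m+jb}\equiv X^m,\\
P'_mE'=E'\tau(P_m)&=\sum_{j\ge0}\epsilon_j(w)w^{|r|j}X^{\vp(m)-jb}\equiv X^{\vp(m)}.
\end{align*}

{\rm(b)} The pairs $(Z_t,Z_{t'})$ for $Z\in\cT_t\cap\cT_{t'}$ are exactly the pairs of finite sums $(\sum a_mP_m,\sum a_mP'_m)$ with $a_m\in\cA$.

{\rm(c)} Suppose that on each line only finitely many $a_m$ are nonzero, and let $F\subset\Z^N$. Then $\sum a_mP_m$ is supported in $F+\Ga^+$ if and only if $m\in F+\Ga^+$ whenever $a_m\ne0$. Likewise, $\sum a_mP'_m$ is supported in $F+\Ga'^+$ if and only if $\vp(m)\in F+\Ga'^+$ whenever $a_m\ne0$.

{\rm(d)} If $m\in\Delta_g$ and $\ga\in\Delta_0$, then $P_mP_\ga=\sum a_{m'}P_{m'}$ and $P'_mP'_\ga=\sum a_{m'}P'_{m'}$ with the same $a_{m'}\in\cA$. Here $m'$ runs over the elements of $\Delta_g$ on the line of $m+\ga$.
\end{lemma}

\begin{proof}
(a) Let $Y=X^b$. By \eqref{compat}, $X^mY^j=w^{rj}X^{m+jb}$ and $f(Y)X^m=X^mf(w^{-2r}Y)$. Also $E_w(w^2Y)=(1+wY)E_w(Y)$. The $q$-binomial theorem now gives $E^{-1}X^mE=P'_m$ for $r\ge0$, and $EX^mE^{-1}=P_m$ for $r\le0$. So $P_mE=EP'_m$, and this equals $X^mE$ for $r\ge0$ and $EX^m$ for $r\le0$. This proves the first line. The second is the same computation with $(b,r,m)$ replaced by $(-b,-r,\vp(m))$.

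(b) The relation $Z_tE=EZ_{t'}$ is preserved under sums and products. By (a), it holds for the old and the new $k$-th cluster variable and for the $X^{\pm e_i}$, $i\ne k$. Hence $P_m$ and $P'_m$ are the two expansions of one element. That element is a monomial of $t$ if $r\ge0$ and a monomial of $t'$ if $r\le0$, with nonnegative $k$-th exponent in both cases.

Conversely, let $Z\in\cT_t\cap\cT_{t'}$. For large $n$ the relation holds for $X^{ne_k}Z$. It holds for $X^{ne_k}$, and therefore for $Z$. Multiplication by $E$ respects lines. On lines with $r\ge0$ take the $a_m$ to be the coefficients of $Z_t$, and on the other lines those of $Z_{t'}$. Then (a) gives the assertion.

(c) On a given line, let $m^-$ and $m^+$ be the first and the last index, in the direction of $b$, with $a_m\ne0$. Then $m^-$ lies in the support of the first sum and $\vp(m^+)$ in that of the second. Both claims follow, since $b\in\Ga^+$ and $-b\in\Ga'^+$.

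(d) The two products are supported on the line of $m+\ga$, and in $g+\Ga^+$ and $\vp(g)+\Ga'^+$ respectively. Apply (b) and (c).
\end{proof}

\subsection{The formal upper cluster algebra}
The proof of Lemma \ref{strings}(b) describes the elements $P_m$ in a way that is symmetric in $t$ and $t'$. Hence the next definition does not depend on an orientation of the edges of the tree of seeds.

\begin{definition}
A \emph{tropical point} is a family $g=(g_t)$ of vectors in $\Z^N$ such that $g_{t'}=\vp(g_t)$ along every edge. The \emph{formal upper cluster algebra} $\widehat\UU$ consists of the families $Z=(Z_t)\in\prod_t\widehat\cT_t$ such that, along every edge,
\[
Z_t=\sum a_mP_m\qquad\text{and}\qquad Z_{t'}=\sum a_mP'_m
\]
for some $a_m\in\cA$, only finitely many of which are nonzero on each line.
\end{definition}

In the original coordinates of $t'$, the rule for tropical points is the familiar one:
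\begin{equation}\label{trop}
g'_k=-g_k,\qquad g'_i=g_i+[b_{ik}]_+[g_k]_+-[-b_{ik}]_+[-g_k]_+\quad(i\ne k).
\end{equation}
A tropical point can be prescribed freely at one seed. Only finitely many pairs of lines contribute to a given line of a product, so $\widehat\UU$ is an algebra by Lemma \ref{strings}(b). It is stable under the bar involution, and each of its elements is determined by any one component. If one component is a finite sum, then all are, and the elements with this property form the subalgebra $\UU$.

\section{The series $S_t$}\label{sec:S}

\subsection{Attractor coefficients}
Let $C$ be a submonoid of a monoid generated by linearly independent vectors of $\Z^N$. Denote by $G(C)$ the group of series over $\cK$ with support in $C$ and constant term $1$. Let $0\ne\ga\in\Z^N$. Solving recursively for the coefficients, one sees that each $S\in G(C)$ has a unique factorization
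\begin{equation}\label{factor}
S=S_{<}\,S_{=}\,S_{>}
\end{equation}
in $G(C)$ such that $\om(\ga,\cdot)$ is respectively negative, zero and positive on the nonzero exponents of the three factors. Let $\pi_\ga$ be the operator which deletes all terms with exponents outside $\Q_{>0}\ga$. Following \cite{KS}, put
\[
\Psi_\ga(S):=\exp(\pi_\ga\log S_=),
\]
computed over $\Q((v))$. Let $\psi_\ga(S)$ be the coefficient of $X^\ga$ in $\Psi_\ga(S)$. By uniqueness in \eqref{factor}, it does not depend on the choice of $C$. For the same reason, $\psi_{\tau\ga}(\tau S)=\psi_\ga(S)$ for every automorphism $\tau$ of $(\Z^N,\om)$.

\begin{lemma}\label{psi}
{\rm(a)} If $\ga\notin C$, then $\psi_\ga(S)=0$. If $\ga\in C$, then $\psi_\ga(S)-S_\ga$ lies in $\cK$ and depends only on the $S_\alpha$ with $\alpha,\ga-\alpha\in C\setminus\{0\}$.

{\rm(b)} Let $b\in C\setminus\Q_{\ge0}\ga$, $F\in G(\N b)$ and $R\in G(C)$. If $\om(\ga,b)\ge0$, then $\psi_\ga(RF)=\psi_\ga(R)$. If $\om(\ga,b)\le0$, then $\psi_\ga(FR)=\psi_\ga(R)$.
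\end{lemma}

\begin{proof}
Let $C_0:=\{\alpha\in C\mid\om(\ga,\alpha)=0\}$. If $\alpha,\beta\in C_0$ and $\alpha+\beta\in\Q\ga$, then $\om(\alpha,\beta)=\om(\alpha,\alpha+\beta)=0$. So $\pi_\ga$ kills the commutators of series supported in $C_0$. By the Baker--Campbell--Hausdorff formula, $\Psi_\ga$ is multiplicative on $G(C_0)$.

(a) Write $S_=$ as an ordered infinite product of factors $1+c_\alpha X^\alpha$ with $c_\alpha\in\cK$, $\alpha\in C_0$. Then $\Psi_\ga(S)$ is the product of those factors for which $\alpha\in\Q_{>0}\ga$, so it has coefficients in $\cK$. The other claims are clear from the construction.

(b) If $\om(\ga,b)>0$, then $F$ is absorbed into $R_>$. If $\om(\ga,b)=0$, then $RF=R_<(R_=F)(F^{-1}R_>F)$ is the factorization \eqref{factor}, and $\Psi_\ga(F)=1$. The proof for $FR$ is symmetric.
\end{proof}

\subsection{Definition and mutation of $S_t$}

\begin{definition}\label{defS}
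Let $S_t$ be the element of $G(\Ga_t^+)$ such that:
\begin{enumerate}
\item[(i)] $S_t\equiv1$.
\item[(ii)] For $j\in\ex$ and $n>0$, the coefficient of $X^{nb_j}$ is $\epsilon_n(v^{d_j})$.
\item[(iii)] For all other nonzero $\ga\in\Ga_t^+$, we have $\psi_\ga(S_t)\in\Z[v^{-1}]$.
\end{enumerate}
\end{definition}

By Lemma \ref{psi}(a) and the first decomposition in \eqref{split}, these conditions determine the coefficients one after another. So $S_t$ exists and is unique.

\begin{proposition}\label{mutS}
In the notation of \S{\rm\ref{single}}, there are $\rho_\ga\in\cO$ for $\ga\in\Delta_0$, with $\rho_0=1$ and $\rho_\ga\in v\cO$ for $\ga\neq0$, such that $R:=\sum\rho_\ga P_\ga$ and $R':=\sum\rho_\ga P'_\ga$ satisfy
\[
S_t=RE=ER',\qquad S_{t'}=R'E',\qquad R'\in G(\Ga^+\cap\Ga'^+).
\]
\end{proposition}

\begin{proof}
For $\ga=\sum n_jb_j\in\Ga$, put $\beta^\pm:=\sum_{j\ne k}[\pm b_{kj}]_+n_j$, so that $\ga_k=\beta^+-\beta^-$. By \eqref{newcol}, the coefficients of $b_k'$ in $\ga$, $\tau(\ga)$ and $\vp(\ga)$ are respectively
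\[
\beta^+-n_k,\qquad\beta^--n_k,\qquad\min(\beta^+,\beta^-)-n_k .
\]
For $j\ne k$, the coefficient of $b_j'$ is $n_j$ in all three cases. Define the monoids
\[
C:=\{\ga\in\Ga^+\mid n_k\le\beta^-\},\qquad C':=\{\ga\in\Ga^+\mid n_k\le\beta^+\}.
\]
Then $C'=\Ga^+\cap\Ga'^+$, $\tau(C)\subseteq\Ga'^+$ and $\Delta_0=C\cap C'$. All nonzero elements of $C$ and $C'$ have positive height. Among the $\ga$ with $\ga_k\ge0$, the sets $\Delta_0$ and $C$ agree. Among those with $\ga_k\le0$, the sets $\Delta_0$ and $C'$ agree. For $\ga\in\Delta_0$, the sum $P_\ga$ is supported in $C$ and $P'_\ga$ is supported in $C'$.

For the moment let $\rho_0=1$ and let the other $\rho_\ga\in v\cO$ be arbitrary. Then $R\in G(C)$ and $R'\in G(C')$. By Lemma \ref{strings}(a),
\[
S:=RE=ER'\in G(\Ga^+),\qquad S':=R'E'=E'\tau(R)\in G(\Ga'^+),
\]
and $S\equiv1$, $S'\equiv1$. We will choose the $\rho_\ga$ so that $S$ and $S'$ also satisfy (ii) and (iii) for $t$ and $t'$ respectively. The proposition then follows by uniqueness.

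On the line $\Z b$, the series $S$ and $S'$ reduce to $E$ and $E'$. This is (ii) for $j=k$. For $j\neq k$, the vector $nb_j$ is the only element of $\Delta_0$ on its line. Thus $\rho_{nb_j}$ is the coefficient both of $X^{nb_j}$ in $S$ and of $X^{nb_j'}$ in $S'$. Setting $\rho_{nb_j}:=\epsilon_n(v^{d_j})$ gives (ii).

Let $\ga\in\Ga$ have positive height. We claim that
\begin{equation}\label{psimut}
\psi_\ga(S)=\psi_{\vp(\ga)}(S')=
\begin{cases}\psi_\ga(R),&\text{if }\ga_k\ge0,\\ \psi_\ga(R'),&\text{if }\ga_k\le0.\end{cases}
\end{equation}
If $\ga_k\ge0$, then $\om(\ga,b)\ge0$, $\vp(\ga)=\tau(\ga)$ and $\om(\tau(\ga),-b)\le0$. In this case apply Lemma \ref{psi}(b) to $S=RE$ and $S'=E'\tau(R)$. If $\ga_k\le0$, then $\vp(\ga)=\ga$, and we apply it to $S=ER'$ and $S'=R'E'$. This proves \eqref{psimut}.

If $\ga\notin\Delta_0$, then \eqref{psimut} vanishes by Lemma \ref{psi}(a), applied to $C$ or to $C'$. If $\ga\in\Delta_0$, then $\rho_\ga$ is the coefficient of $X^\ga$ in $R$ when $\ga_k\ge0$, and in $R'$ when $\ga_k\le0$. By the same lemma, \eqref{psimut} is then the sum of $\rho_\ga$ and an element of $\cK$ which depends only on the $\rho_\alpha$ with $\hgt\alpha<\hgt\ga$. By \eqref{split} and induction on the height, we can choose the remaining $\rho_\ga\in v\cO$ so that \eqref{psimut} lies in $\Z[v^{-1}]$. Since $\vp$ is a bijection of $\Ga$ which preserves the height and sends $nb_j$ to $nb_j'$ for $j\neq k$, $n>0$, this gives (iii) for both series.
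\end{proof}

\subsection{Maximal green sequences}
The next result identifies $S_t$ with the product of quantum dilogarithms considered by Keller \cite{Ke}. It is not needed in the later proofs. Let $t=t_0,t_1,\dots,t_\ell$ be the seeds along a maximal green sequence $k_1,\dots,k_\ell$, and transport all exponents to $t$ by the successive maps $\iota$. Formula \eqref{newcol} is the recursion for $c$-vectors at a green index. So the $k_j$-th column $c_j$ of $t_{j-1}$ lies in $\Ga^+_t$, and $\Ga^+_{t_\ell}\subseteq-\Ga^+_t$. Let $E_j$ and $E_j'$ be the dilogarithms $E$ and $E'$ of the $j$-th mutation; their arguments are $X^{c_j}$ and $X^{-c_j}$.

\begin{proposition}\label{green}
We have $S_t=E_1\cdots E_\ell$. In particular, $E_1\cdots E_\ell\equiv1$.
\end{proposition}

\begin{proof}
We show by induction that there are $R_j\in G(\Ga_t^+\cap\Ga^+_{t_j})$ with
\[
S_t=E_1\cdots E_jR_j,\qquad S_{t_j}=R_jE'_1\cdots E'_j .
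\]
Take $R_0=S_t$, and fix a linear form $\theta$ which is positive on $\Ga_t^+\setminus\{0\}$. Proposition \ref{mutS} gives $S_{t_j}=E_{j+1}R'$ and $S_{t_{j+1}}=R'E'_{j+1}$ with $R'\in G(\Ga^+_{t_j}\cap\Ga^+_{t_{j+1}})$. As in \eqref{factor}, write $R'=R_{j+1}R''$ in this group, where $\theta>0$ on the nonzero exponents of $R_{j+1}$ and $\theta\le0$ on those of $R''$. Uniqueness of such a factorization of $S_{t_j}$ gives $R_j=E_{j+1}R_{j+1}$ and $R''=E'_1\cdots E_j'$. This proves the inductive step. Finally, $R_\ell=1$ because $\Ga_t^+\cap\Ga_{t_\ell}^+=\{0\}$.
\end{proof}

\section{Canonical bases}

\subsection{Statements of the main results}
We begin with the construction in one seed.

\begin{lemma}\label{KL}
{\rm(a)} For each $g\in\Z^N$ there is a unique bar-invariant $L^t_g\in\widehat\cT_t$ with $L_g^tS_t\equiv X^g$. It is pointed at $g$.

{\rm(b)} Each $Z\in\widehat\cT_t$ is uniquely a sum $\sum c_gL^t_g$ over a bounded set, with $c_g\in\cA$. The coefficients of $ZS_t$ lie in $\cO$ if and only if all $c_g$ lie in $\Z[v]$. In that case $ZS_t\equiv\sum c_g(0)X^g$.
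\end{lemma}

\begin{proof}
The coefficient of $X^m$ in $ZS_t$ is $Z_m$ plus a finite combination of the $Z_{m'}$ with $m'<m$. By the second decomposition in \eqref{split}, a bar-invariant solution pointed at $g$ can be constructed recursively. Suppose that $Z\neq0$ is bar-invariant and $ZS_t\equiv0$. For a minimal $m\in\supp Z$, the coefficient $Z_m$ is then bar-invariant and lies in $v\cO$, which is impossible. This proves (a).

The expansion in (b) exists and is unique because the $L_g^t$ are pointed. If $g$ is minimal with $c_g\notin\Z[v]$, then the coefficient of $X^g$ in $ZS_t$ lies in $c_g+\cO$, and so not in $\cO$. The remaining claims are clear.
\end{proof}

The following is the precise form of Theorem A.

\begin{theorem}\label{main}
For every quantum seed, the following hold.
\begin{enumerate}
\item[(a)] For each tropical point $g$, the family $L_g:=(L^t_{g_t})_t$ belongs to $\widehat\UU$.
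\item[(b)] For each $Z\in\widehat\UU$ there are unique $c_g\in\cA$, indexed by the tropical points, such that for every seed $t$ the set $\{g_t\mid c_g\ne0\}$ is bounded and $Z_t=\sum c_gL^t_{g_t}$.
\item[(c)] Each cluster monomial $X^a$ of a seed $t$ equals the element $L_g$ with $g_t=a$.
\item[(d)] For each cluster monomial $X^a$ of $t$ and each $g\in\Z^N$,
\[
v^{-\om(a,g)}X^aL^t_g\in L^t_{a+g}+\sum_{h>a+g}v\Z[v]\,L^t_h .
\]
\end{enumerate}
\end{theorem}

In particular, cluster monomials are pointed Laurent polynomials in every seed. These known facts \cite{BZ1,GHKK} are not used in the proof.

A seed $t_0$ is \emph{injective-reachable} \cite{Q1} if there is a seed $t_1$ whose exchangeable cluster variables have, in $t_0$, the degrees $-e_k$, $k\in\ex$, modulo the frozen coordinates. By Theorem \ref{main}(c), the normalized product of these variables is $L_\xi$ for a tropical point $\xi$, and
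\begin{equation}\label{R}
(\xi_{t_0})_k\le0\qquad\text{and}\qquad(\xi_{t_1})_k>0,\qquad\forall\,k\in\ex .
\end{equation}

\begin{theorem}\label{finite}
Assume that \eqref{R} holds for some tropical point $\xi$ and some seeds $t_0$, $t_1$.
\begin{enumerate}
\item[(a)] We have $\widehat\UU=\UU$, and the $L_g$ form an $\cA$-basis of $\UU$.
\item[(b)] For $Z,Z'\in\UU$, the sum $(Z,Z'):=\sum_m(Z_tS_t)_m(Z'_tS_t)_m$ converges in $\cK$ and does not depend on $t$. We have $(L_g,L_h)\in\delta_{gh}+v\cO$. Every bar-invariant $Z\in\UU$ with $(Z,Z)\in1+v\cO$ is of the form $\pm L_g$.
\item[(c)] The $\cA$-algebra $\UU$ is finitely generated and noetherian.
\end{enumerate}
\end{theorem}

A common triangular basis \cite[\S6]{Q1} is a bar-invariant basis which is indexed by the tropical points and pointed accordingly in every seed, which contains the cluster monomials, and which satisfies Theorem \ref{main}(d) for all cluster variables. There is at most one such basis. Thus Theorems \ref{main} and \ref{finite} imply Theorem B.

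\subsection{Examples}

\begin{example}\label{triangle}
Consider an oriented triangle with $n\ge1$ arrows on each side, with principal coefficients and all $d_k=1$. Thus $\om(b_1,b_2)=\om(b_2,b_3)=\om(b_3,b_1)=n$. Let $\epsilon:=-v/(1-v^2)$ and $\ga:=b_1+b_2+b_3$. The coefficients of $S=S_t$ at $b_i$ and at $b_i+b_j$, $i\neq j$, are $\epsilon$ and $\epsilon^2v^n$. Since $\om(\ga,\Ga_t)=0$, the number $\psi_\ga(S)$ is the coefficient of $X^\ga$ in $\log S$, namely
\[
\psi_\ga(S)=S_\ga-\epsilon^3(2v^n-v^{-n}).
\]
The series of the cluster scattering diagram is normalized by $\psi_\ga=0$, so its coefficient at $\ga$ has lowest term $v^{3-n}$. For $n\ge3$ that series is not congruent to $1$, and with it even the element $1$ would fail \eqref{def}. This is the reason for condition (iii) of Definition \ref{defS}. For $n=3$ it gives $\psi_\ga(S)=-1$.
\end{example}

\begin{example}
The skew-symmetrizable matrix
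\[
\begin{bmatrix}0&-2&0&3\\1&0&-1&0\\0&2&0&-3\\-1&0&1&0\end{bmatrix}
\]
has no global unfolding \cite{LZ}. Mutate it in the directions $1,3,2,4,1,3,4,1,4,2$. Under \eqref{trop}, the vector $(-1,-1,-1,-1)$ becomes successively
\begin{gather*}
(1,-1,-1,-2),\ (1,-2,1,-2),\ (1,2,-3,-2),\ (-5,2,-3,2),\ (5,2,-3,-3),\\
(5,-1,3,-3),\ (-4,-1,3,3),\ (4,-1,3,-1),\ (1,-1,3,1),\ (1,1,1,1).
\end{gather*}
So \eqref{R} holds, and Theorem \ref{finite} applies to every quantum seed with this principal part.
\end{example}

\subsection{Proof of Theorem \ref{main}}
(a) Fix an edge as in \S\ref{single} and a vector $g\in\Z^N$. Let $R$ and $R'$ be as in Proposition \ref{mutS}. For bar-invariant $c_m\in\cA$, $m\in\Delta_g$, with $c_g=1$, consider
\[
L:=\sum_{m\in\Delta_g}c_mP_m\in\widehat\cT_t,\qquad L':=\sum_{m\in\Delta_g}c_mP'_m\in\widehat\cT_{t'} .
\]
By Lemma \ref{strings}(d), there are $u_m\in\cK$, $m\in\Delta_g$, such that $LR=\sum u_mP_m$ and $L'R'=\sum u_mP'_m$. Recall that $\rho_0P_0=1$ and that the nonzero elements of $\Delta_0$ have positive height. Hence $u_g=1$, and $u_m-c_m$ depends only on the $c_{m'}$ with $\hgt(m'-g)<\hgt(m-g)$. By \eqref{split}, we can choose the $c_m$ recursively so that $u_m\in v\cO$ for all $m\ne g$. Proposition \ref{mutS} and Lemma \ref{strings}(a) now give
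\begin{equation}\label{both}
LS_t=\sum u_mP_mE\equiv X^g,\qquad L'S_{t'}=\sum u_mP'_mE'\equiv X^{\vp(g)} .
\end{equation}
Both $L$ and $L'$ are bar-invariant, so $L=L^t_g$ and $L'=L^{t'}_{\vp(g)}$ by Lemma \ref{KL}(a). This proves (a). We denote the coefficients just found by $c_{g,m}$.

(b) By Lemma \ref{KL}(b), it suffices to compare the expansions in two adjacent seeds. Write $Z_t=\sum a_mP_m$ and $Z_{t'}=\sum a_mP'_m$, and let $\Omega$ be the union of the $\Delta_m$ with $a_m\ne0$. By Lemma \ref{strings}(c), $\Omega$ is bounded for $t$ and $\vp(\Omega)$ is bounded for $t'$. Also $\Delta_g\subseteq\Omega$ for all $g\in\Omega$. The unitriangular system $a_m=\sum_{g\in\Omega}c_gc_{g,m}$, $m\in\Omega$, therefore has a solution with $c_g\in\cA$. For this solution, $Z_t=\sum c_gL^t_g$ and $Z_{t'}=\sum c_gL^{t'}_{\vp(g)}$.

(c), (d) For a cluster monomial $X^a$, the form $\om(a,\cdot)$ is nonnegative on $\Ga^+_t$ by \eqref{compat}. Hence, for a series $V$ supported in $g+\Ga_t^+$,
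\begin{equation}\label{shift}
V\equiv X^g\quad\Longrightarrow\quad v^{-\om(a,g)}X^aV\equiv X^{a+g}.
\end{equation}
Taking $V=S_t$ gives $X^a=L^t_a$, which proves (c). Taking $V=L_g^tS_t$ and applying Lemma \ref{KL}(b) gives (d), since $v^{-\om(a,g)}X^aL_g^t$ is pointed at $a+g$. \qed

\subsection{Proof of Theorem \ref{finite}}
The finiteness arguments below are variants of those in \cite[\S8]{GHKK} and \cite{Q4}. The next lemma is a formal version of the tropical invariant of \cite{C}.

\begin{lemma}\label{val}
For a tropical point $\xi$ and $0\neq Z\in\widehat\UU$, the quantity
\[
D_\xi(Z):=\sup\{\om_t(\xi_t,m)\mid m\in\supp Z_t\}\in\Z\cup\{\infty\}
\]
does not depend on $t$.
\end{lemma}

\begin{proof}
Consider one edge and one line, on which $m_k=r$. Let $m^-$ and $m^+$ be as in the proof of Lemma \ref{strings}(c), and put $m^*:=m^++[-r]_+b$. On this line, the extreme exponents of $Z_t$ are $m^-$ and $m^*$. Those of $Z_{t'}$ are $m^-$ and $m^++[r]_+b=\tau(m^*)$. If $(\xi_t)_k\le0$, then $\xi_{t'}=\xi_t$ and both maxima are attained at $m^-$. If $(\xi_t)_k\ge0$, then $\xi_{t'}=\tau(\xi_t)$ and the maxima are attained at $m^*$ and $\tau(m^*)$. They agree because $\tau$ preserves $\om$.
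\end{proof}

Now let $\xi$ satisfy \eqref{R}, and put $\ell_i:=\om_{t_i}(\xi_{t_i},\cdot)$ for $i=0,1$. By \eqref{compat}, $\ell_0$ is nonpositive on $\Ga_{t_0}^+$, while $\ell_1$ is positive on the generators of $\Ga^+_{t_1}$. Consequently:
\begin{enumerate}
\item[($*$)] The form $\ell_0$ is bounded above on every set that is bounded for $t_0$. A set that is bounded for $t_1$, and on which $\ell_1$ is bounded above, is finite.
\end{enumerate}
Since $L_g$ is pointed in both seeds, Lemma \ref{val} gives
\begin{equation}\label{ineq}
\ell_1(g_{t_1})\le D_\xi(L_g)=\ell_0(g_{t_0})\qquad\text{for all tropical points }g .
\end{equation}

\begin{proof}[Proof of Theorem {\rm\ref{finite}(a)}]
Let $0\ne Z\in\widehat\UU$. Computing in $t_0$, we see that $D_\xi(Z)<\infty$. By ($*$), $Z_{t_1}$ is a finite sum, so $Z\in\UU$. Expand $Z=\sum c_gL_g$ as in Theorem \ref{main}(b). For $c_g\ne0$, the numbers $\ell_0(g_{t_0})$ are bounded above. By \eqref{ineq}, so are the $\ell_1(g_{t_1})$. By ($*$), the expansion is finite.
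\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{finite}(b)}]
Fix a tropical point $g$ and put $V^t:=L^t_{g_t}S_t$; its coefficients lie in $\cO$. For $n\ge0$, let $\Lambda_n^t:=\{m\mid V^t_m\notin v^{n+1}\cO\}$. Convergence will follow from (a) once we show that these sets are finite.

Consider an edge and a line with $m_k=r$, and set $a_i:=\epsilon_i(w)w^{|r|i}\in v^i\cO$. Write $(\sum a_iz^i)^{-1}=\sum a'_jz^j$; then $a'_j\in v^j\cO$. By \eqref{both} and Lemma \ref{strings}(a),
\begin{equation}\label{conv}
V^t_m=\sum_{i\ge0}a_iu_{m-ib},\qquad V^{t'}_{\vp(m)}=\sum_{i\ge0}a_iu_{m+ib},
\end{equation}
where only finitely many $u_m$ on the line are nonzero. The second formula gives $u_m=\sum_{j\geq0} a'_jV^{t'}_{\vp(m)+jb}$. Substituting this into the first, we see that if $m\in\Lambda^t_n$, then $\vp(m)+sb\in\Lambda_n^{t'}$ for some $|s|\le n$. In particular, it suffices to prove that $\Lambda_n^{t_1}$ is finite.

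Let $h$ be a tropical point with $h_{t_1}\in\Lambda^{t_1}_n$, and apply the last observation along the path from $t_1$ to $t_0$. The maps \eqref{trop} are Lipschitz. So $h_{t_0}$ lies within distance $cn$ of $\Lambda_n^{t_0}\subseteq g_{t_0}+\Ga^+_{t_0}$, where $c$ depends only on the path. Hence $\ell_0(h_{t_0})$ is bounded above independently of $h$. By \eqref{ineq} and ($*$), $\Lambda_n^{t_1}$ is finite.

For invariance, take two basis elements, with coefficients $u_m$ and $\tilde u_m$ in \eqref{both}. By \eqref{conv}, the contribution of a line to their pairing equals
\[
\sum_{m}\sum_{s\in\Z}u_m\tilde u_{m+sb}\sum_{i\ge0}a_ia_{i+|s|}
\]
both for $t$ and for $t'$, where $m$ runs over the line.

The relation $(L_g,L_h)\in\delta_{gh}+v\cO$ is immediate from \eqref{def}. Let $Z=\sum c_gL_g\neq0$ be bar-invariant, and let $v^{-n}$ be the lowest power of $v$ occurring in the $c_g$. The $c_g$ are bar-invariant, so $n\ge0$. The lowest term of $(Z,Z)$ is $v^{-2n}$ times the sum of the squares of the coefficients of $v^{-n}$ in the $c_g$. If this term is $1$, then all $c_g$ are integers and $Z=\pm L_g$ for some $g$.
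\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{finite}(c)}]
For $t=t_0$ and $t=t_1$, choose finitely many integral linear forms $\ell$ which generate the cone of linear forms that are nonpositive on $\Ga^+_t$. For a tropical point $g$, let $f(g)$ be the maximum of $\ell(g_t)$ over all these pairs $(t,\ell)$. We identify $g$ with $g_{t_0}$, so that $f$ is a positively homogeneous, integral, piecewise linear function. If $f(g)\le0$, then $g_{t_i}\in\Q_{\ge0}\Ga^+_{t_i}$ for $i=0,1$, and \eqref{ineq} forces $g=0$. So the sets $\{g\mid f(g)\le n\}$ are finite.

For each pair $(t,\ell)$ and each $Z=\sum c_gL_g\neq 0$, pointedness shows that the maximum of $\ell$ on $\supp Z_t$ equals the maximum of $\ell(g_t)$ over $c_g\ne0$. Hence the spans $\UU_n$ of the $L_g$ with $f(g)\le n$ form an algebra filtration of $\UU$. We have
\[
L_gL_h\in v^{\om(g,h)}L_{g+h}+\sum_{m>g+h}\cA L_m .
\]
So $f$ is subadditive, and $\Sigma:=\{(g,n)\mid f(g)\le n\}$ is the set of lattice points of a rational polyhedral cone. By Gordan's lemma, it is a finitely generated monoid.

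The Rees algebra $\bigoplus_n\UU_n$ has a basis indexed by $\Sigma$, and each graded piece has finite rank. Filter these pieces by a total group order on $\Z^N$ refining $\le$. The associated graded algebra is a twisted monoid algebra of $\Sigma$ over $\cA$. It is a quotient of a quantum affine space, so it is finitely generated and noetherian. Both properties pass to the Rees algebra, and then to its quotient $\UU$.
\end{proof}

\section{Canonical bases of quantum nilpotent algebras}

\subsection{Statement of the result}
Let
\[
R=\Q(q^{1/2})[x_1][x_2;\theta_2,\delta_2]\cdots[x_N;\theta_N,\delta_N]
\]
be a symmetric quantum nilpotent algebra (CGL extension) with torus $\cH$. Thus there are $h_l\in\cH$ with $h_l\cdot x_j=\theta_l(x_j)=\lambda_{lj}x_j$ for $j<l$, and $h_l\cdot x_l=\lambda_lx_l$, where $\lambda_l$ is not a root of unity. Assume that the hypotheses of \cite[Theorem 4.8]{GY} hold over $\cA$, and that the square roots $\nu_{lj}=\nu_{jl}^{-1}$ of the $\lambda_{lj}$ are powers of $q^{1/2}$. Let $R_\cA$ be the $\cA$-subalgebra generated by $x_1,\dots,x_N$.

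By the proof of \cite[Lemma 4.4]{GY}, the $\lambda_l$ with $\delta_l\ne0$ are powers of $q$. By Condition (B) of \cite{GY}, their exponents have the same sign. Replacing $q$ by $q^{-1}$ if necessary, we assume that these exponents are positive, as they are for quantum unipotent cells.

Let $\prec$ be the reverse lexicographic order on $\Z^N$. We use the following facts from \cite[\S3, Theorem 4.8]{GY}.
\begin{enumerate}
\item[(i)] The monomials $x^a:=x_1^{a_1}\cdots x_N^{a_N}$, $a\in\N^N$, form an $\cA$-basis of $R_\cA$. Modulo the $x^{a'}$ with $a'\prec a$, the product $x_N^{a_N}\cdots x_1^{a_1}$ equals $\prod_{j<l}\lambda_{lj}^{a_ja_l}\,x^a$.
\item[(ii)] The algebra $R_\cA$ is a quantum cluster algebra whose frozen variables are not inverted. For each $k$, adjoining the generators in the order
\[
(x_{\sigma(1)},\dots,x_{\sigma(N)})=(x_k,x_{k+1},\dots,x_N,x_{k-1},\dots,x_1)
\]
gives a CGL presentation of $R$. This presentation has a predecessor function $p$ and determines a seed $t_k$ of $R_\cA$, up to renumbering. The exchangeable indices of $t_k$ are the finite values of $p$, and its first cluster variable is $x_k$.
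\item[(iii)] In the seed $t_k$, set $e_{-\infty}:=0$ and $f_j:=e_j-e_{p(j)}$. Then $X^{e_j}$ is a nonzero scalar multiple of $X^{e_{p(j)}}x_{\sigma(j)}$ plus a polynomial in $x_{\sigma(1)},\dots,x_{\sigma(j-1)}$. The element $X^{f_j}$ has the same $\cH$-weight as $x_{\sigma(j)}$, and $v^{\om(f_i,f_j)}=\nu_{\sigma(i)\sigma(j)}$. The elements $X^{b_j}$ are fixed by $\cH$.
\end{enumerate}
The scalars in the compatibility condition of \cite[Theorem 3.11]{GY} also have exponents of one sign. After changing the sign of the exchange matrices if necessary, which does not affect the cluster variables, we may therefore assume \eqref{compat}.

We regard $R_\cA$ as a subalgebra of $\UU$. The $x_l$ are cluster variables, so they are bar-invariant and the bar involution preserves $R_\cA$. Define the normalized PBW basis by
\[
x(a):=\Big(\prod_{j<l}\nu_{lj}^{a_ja_l}\Big)\,x^a,\qquad a\in\N^N .
\]
Let $g(a)$ be the tropical point whose value at $t_1$ is $\sum_la_lf_l$.

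\begin{theorem}\label{CGL}
For each $a\in\N^N$ there is a unique bar-invariant element
\[
B(a)\in x(a)+\sum_{a'\prec a}v\Z[v]\,x(a')
\]
of $R_\cA$, and $B(a)=L_{g(a)}$. These elements form an $\cA$-basis of $R_\cA$ which contains all cluster monomials of $R_\cA$.
\end{theorem}

\begin{remark}
By \cite[\S7]{GY}, the theorem applies to the quantum unipotent cell of any symmetrizable Kac--Moody algebra and any Weyl group element. There the $B(a)$ are the dual canonical basis elements up to powers of $q^{1/2}$, by the characterization of that basis in terms of dual PBW monomials \cite{Ki}. This recovers the theorem of \cite{KKKO,Q2,M}. In general the seeds $t_k$ have reddening sequences \cite{Y}, so Theorem B applies to them too. The proof below uses only Theorem \ref{main}.
\end{remark}

\subsection{Proof of Theorem \ref{CGL}}

\begin{lemma}\label{degree}
For $l\ge k$, the element $x_l$ is pointed at $f_{l-k+1}$ in the seed $t_k$.
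\end{lemma}

\begin{proof}
Put $j:=l-k+1$, so that $\sigma(j)=l$. By (iii) and induction, $x_l$ is a nonzero multiple of $X^{f_j}$ plus a Laurent polynomial in the first $j-1$ cluster variables. Thus $f_j$ is the $\prec$-largest exponent of $x_l$. Being a cluster variable, $x_l$ is pointed at some $g$. Suppose that $\ga:=f_j-g\in\Ga_{t_k}^+$ is nonzero. Then its last nonzero coordinate $\ga_s$ is positive, and $s\le j$.

Put $n_i:=\om(e_i,\ga)$. By \eqref{compat}, $n_i\ge0$ for all $i$, and $n_i=0$ if $i$ is frozen or $i=-\infty$. The vector $\ga$ is an integral combination of $f_1,\dots,f_s$ in which $f_s$ has coefficient $\ga_s$. Consider the element of $\cH$ attached to the $i$-th step of the presentation in (ii). By (iii), it acts on $X^{f_1},\dots,X^{f_{i-1}}$ as conjugation by $X^{f_i}$, and it fixes $X^\ga$. For $i=s$ this element is $h_{\sigma(s)}$, because $s\le j$. It follows that
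\[
\om(f_i,\ga)=0\quad\text{for }i>s,\qquad v^{2\om(f_s,\ga)}\lambda_{\sigma(s)}^{\ga_s}=1 .
\]
The first equation says that $n_i=n_{p(i)}$ for $i>s$. The chain of successors of $s$ ends at a frozen index, so $n_s=0$. The second equation now reads
\[
\lambda_{\sigma(s)}^{\ga_s}=q^{-n_{p(s)}} .
\]
If $p(s)=-\infty$, this makes $\lambda_{\sigma(s)}$ a root of unity. Otherwise $\delta_{\sigma(s)}\ne0$, and the left hand side is a positive power of $q$. Both cases are impossible.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{CGL}}]
Suppose that $a_l=0$ for $l<k$. By Lemma \ref{degree} and the formula for $\om(f_i,f_j)$ in (iii), the element $x(a)$ is pointed at $\sum_{l\ge k}a_lf_{l-k+1}$ in the seed $t_k$. We show by descending induction on $k$ that
\begin{equation}\label{PBW}
x(a)\in L_g+\sum_hv\Z[v]\,L_h\qquad\text{for some tropical point }g .
\end{equation}
This is clear for $a=0$. By Theorem \ref{main}(b), it may be checked in any seed.

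Let $a':=a-a_ke_k$, and let $g'$ be the tropical point in \eqref{PBW} for $a'$. The element $x(a')$ is pointed in $t_k$. So the basis element indexed by its degree occurs in it with coefficient $1$, and this degree must be $g'_{t_k}$. Hence $x(a')S_{t_k}$ is supported in $g'_{t_k}+\Ga^+_{t_k}$ and is congruent to $X^{g'_{t_k}}$. In the seed $t_k$, the element $x(a)$ is the pointed scalar multiple of $x_k^{a_k}x(a')=X^{a_ke_1}x(a')$. Now \eqref{shift} and Lemma \ref{KL}(b) give \eqref{PBW} for $a$. Comparing degrees in $t_1$, we see that $g=g(a)$.

The construction of $B(a)$ is the usual one. By (i), $\overline{x(a)}-x(a)$ is a finite $\cA$-combination of the $x(a')$ with $a'\prec a$. Since $\prec$ well-orders $\N^N$, we may assume by induction that it equals a finite sum $\sum_{a'\prec a}r_{a'}B(a')$. Applying the bar involution gives $\overline{r_{a'}}=-r_{a'}$. So $r_{a'}=c_{a'}-\overline{c_{a'}}$ for some $c_{a'}\in v\Z[v]$, and $B(a):=x(a)+\sum c_{a'}B(a')$ has the required properties.

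By \eqref{PBW}, any element with these properties lies in $L_{g(a)}+\sum_hv\Z[v]L_h$. Its coefficients are bar-invariant, so it equals $L_{g(a)}$. This proves uniqueness and the equality $B(a)=L_{g(a)}$. The $B(a)$ form a basis of $R_\cA$ by unitriangularity. An element $L_g$ which lies in $R_\cA$ is a combination of the $L_{g(a)}$, and hence is one of them. By Theorem \ref{main}(c), this applies to every cluster monomial of $R_\cA$.
\end{proof}

\end{document}
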